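\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{float}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\floatstyle{boxed}\newfloat{Algorithm}{ht}{alg}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vtop}{\bar v_{\mathrm{top}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
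\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Sym}{Sym}

\title{Destabilizing flags via gradient descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scaling algorithms can detect that a vector lies in the null cone of a group action, provided its instability is not too small. They do not produce the one-parameter subgroup that the Hilbert--Mumford criterion promises. Efficient algorithms for finding it are known for the left-right action and for quivers, but have been missing for actions such as those on $3$-tensors and cubic forms.

We show that for any action of a product of general linear groups, gradient descent followed by rounding finds the subspaces of Kempf's optimal destabilizing flag exactly. Every subspace at which the weights jump by at least $\eps$ is computed in time polynomial in the input size and $1/\eps$. The proof rests on one inequality, which bounds both the bit size of these subspaces and their distance from the singular subspaces of the iterate. The algorithm is deterministic for explicitly given tensors. With randomness it also handles polynomials given as black boxes, where the representation has exponential dimension.

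As an application, given a $d$-tensor of slice rank $r$, we find a decomposition into at most $dr/2$ slices in polynomial time. The factor $d/2$ is optimal under the Unique Games Conjecture. We also recover generic slice decompositions exactly, and find linear subspaces of hypersurfaces whose codimension is within a factor $d$ of the smallest.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=\GL(n_1)\times\dots\times\GL(n_k)$ act linearly on a complex vector space $V$, and let $v\in V$. The \emph{null-cone problem} asks whether the origin lies in the closure of the orbit of $v$ under $G$, or under $\SL(n_1)\times\dots\times\SL(n_k)$. By the Hilbert--Mumford criterion \cite{MFK}, this happens exactly when a one-parameter subgroup drives $v$ to the origin. Such a subgroup is described by a weighted flag of subspaces in each $\C^{n_i}$. Kempf \cite{Kempf} proved that the weighted flag that does this fastest is unique up to scaling. Its speed $\gamma$ is the \emph{instability} of $v$.

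For the left-right action on tuples of matrices, the subspaces in question are the shrunk subspaces that certify noncommutative rank. Operator scaling decides whether one exists \cite{GGOW}. Ivanyos, Qiao and Subrahmanyam \cite{IQS} find one by algebraic means, and Hamada and Hirai \cite{HH} by submodular minimization. Franks, Soma and Goemans \cite{FSG} showed that a modified operator Sinkhorn iteration can also be rounded to an exact shrunk subspace. They point to the role of shrunk subspaces as one-parameter subgroups, and to general group actions as the open problem beyond.

Scaling is the one method among these that is known to extend to general actions. It distinguishes $\gamma=0$ from $\gamma\ge\eps$ in time polynomial in $1/\eps$ and the size of the representation \cite{BGOWW,BFGOWW}. What it returns on an unstable input is an ill-conditioned group element. The rounding of \cite{FSG} does not carry over: its bit-size bound comes from Wong sequences and its stability bound from the lattice of shrunk subspaces, and neither is available for $3$-tensors. Suppose, for instance, that an integer $n\times n\times n$ tensor has a zero block of size $0.9n\times0.9n\times0.9n$ in unknown bases. Scaling reports that the tensor is unstable. To our knowledge, no polynomial-time algorithm was known to find a basis in which the instability can be seen.

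\subsection{Our contribution}

We solve the search problem for all actions of $G$, in the same range of parameters in which scaling solves the decision problem.

\begin{theorem}[informal, see Theorem~\ref{thm:main} and Corollary~\ref{cor:nullcone}]\label{thm:intro}
Let $v$ have integer coordinates. In time polynomial in the input size and $1/\eps$, one can compute exactly every subspace of Kempf's flag at which the weights jump by at least $\eps$. If $\gamma\ge\eps$, one also obtains a rational one-parameter subgroup that drives $v$ to the origin at speed at least $(1-\eps)\gamma$.

The algorithm is deterministic if $v$ is an explicit tuple of tensors. It is randomized if $v$ is a polynomial given as a black box, and its running time is then polynomial in the degree and the number of variables.
\end{theorem}

The algorithm runs gradient descent on the logarithm of the norm. It then takes the singular value decomposition of the last iterate, and rounds the spectral projections at large gaps by continued fractions.

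The analysis comes from a single lower bound on $\norm{g\cdot v}$ that holds for all $g\in G$ (Theorem~\ref{thm:key}). Each subspace $U$ of Kempf's flag contributes two nonnegative terms to this bound, both multiplied by the jump at $U$. The first is the height of $U$, which measures its bit size. The second measures how far $g$ is from contracting $U$ as much as possible. Setting $g=I$ shows that $U$ has polynomial bit size (Corollary~\ref{cor:height}). Gradient descent nearly attains the bound, and this forces a singular subspace of the iterate to be exponentially close to $U$ (Theorem~\ref{thm:close}).

For black-box polynomials we are not aware of an earlier efficient algorithm even for the decision problem. Scaling algorithms need the Hermitian norm of $g\cdot f$, and for a product of linear forms this is already a permanent. We replace the logarithm of the norm by the Gaussian average of $\log|g\cdot f|$. This function is still geodesically convex, and it can be estimated by sampling.

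The running time is polynomial in $1/\eps$ and not in $\log(1/\eps)$. Since tensors can have exponentially small positive instability \cite{FR}, we do not settle whether the exact null-cone problem can be solved in polynomial time.

\subsection{Applications: slice rank and linear subspaces of hypersurfaces}

A \emph{slice} in $\C^{n_1}\otimes\dots\otimes\C^{n_d}$ is the product of a vector in one factor with a tensor in the other factors. The \emph{slice rank} of $T$ is the least number of slices that sum to $T$ \cite{ST}. It is the linear-algebraic counterpart of the vertex cover number of a $d$-partite hypergraph, and is NP-hard to compute for $d=3$ \cite{BILPS}. We determine how well it can be approximated.

\begin{theorem}[informal, see Theorems~\ref{thm:slice} and~\ref{thm:hard}]
Given an integer $d$-tensor of slice rank $r$, one can find a decomposition into at most $dr/2$ slices in polynomial time. For each $d\ge3$, achieving a factor $d/2-\eps$ is Unique-Games-hard under randomized reductions.
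\end{theorem}

The theorem also holds for tuples of tensors. For $d=2$ it then computes the noncommutative rank together with a maximally shrunk subspace. The analogous problem for a form $f$ of degree $d$ is to write $f=\ell_1q_1+\dots+\ell_rq_r$ with linear $\ell_j$, that is, to find a large linear subspace inside the hypersurface $f=0$.

\begin{theorem}[informal, see Theorems~\ref{thm:slice} and~\ref{thm:generic}]
Given a black box for an integer form $f=\ell_1q_1+\dots+\ell_rq_r$ of degree $d$ in $n$ variables, one can find such an expression with at most $dr$ terms in randomized polynomial time. If $d\ge3$, $dr<n$ and the $q_j$ are generic, one can recover the span of the $\ell_j$ exactly. Likewise, a generic tensor in $(\C^n)^{\otimes d}$ with $r<n/d$ slices in each direction can be decomposed exactly.
\end{theorem}

\subsection{Related work}

Hirai and Sakabe \cite{HS} proved that gradient descent on an unbounded convex function on a Hadamard manifold converges to the optimal direction at infinity. For group actions this is Kempf's direction. Hirai \cite{Hirai25} and Do\u{g}an, Sakabe and Walter \cite{DSW} extended the method to other convex objectives on moment polytopes. Our descent step is their Hadamard mirror descent. The guarantees of \cite{DSW} concern optimal values, including Derksen's $G$-stable rank, which is within a factor $d/2$ of the slice rank \cite{Derksen}. What we add is the exact algebraic object behind the value.

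For quivers, flags can be found by reduction to shrunk subspaces \cite{Cheng,IOS}. For subspace packing, Hirai \cite{Hirai26} optimizes directly over flags, without a bound on bit complexity. For general tensors, exact computations have relied on solving polynomial systems \cite{vdB}.

Several ingredients of our proof are known. The leading part of an unstable vector is semistable for a Levi subgroup, by Kirwan \cite{Kirwan}, Ness \cite{Ness}, and Ramanan and Ramanathan \cite{RR}. Integer invariants bound the norms of semistable vectors from below \cite{GGOW,BGOWW}. The link between semistability and heights goes back to Bost \cite{Bost} and Zhang \cite{Zhang}, and Zhang also uses a logarithmic integral in place of a Hermitian norm. Rounding projections by continued fractions is taken from \cite{FSG}, and the threshold rounding for slice rank is due to Lov\'asz \cite{Lovasz}.

\paragraph{Organization of the paper.}
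Section~\ref{sec:pre} fixes definitions. Section~\ref{sec:high} treats binary forms as a warm-up and then states the algorithm and the theorems needed to analyze it. Section~\ref{sec:key} proves the lower bound, Section~\ref{sec:descent} analyzes the descent, and Section~\ref{sec:round} the rounding. Section~\ref{sec:bb} deals with black boxes and Section~\ref{sec:slice} with the applications. Finite precision is handled in Appendix~\ref{sec:finite}.

\section{Definitions and preliminaries}\label{sec:pre}

\paragraph{Notation.}
The field $\K$ is $\Q$ or $\Q[\sqrt{-1}]$, and $\cO$ is $\Z$ or $\Z[\sqrt{-1}]$ accordingly. \emph{Integral} means having coordinates in $\cO$. We put $n=\sum_i n_i$ and view $g\in G$ as a block-diagonal $n\times n$ matrix with blocks $g^{(i)}$. The space of block-diagonal Hermitian matrices is $\cH$, with $\ip{X,Y}=\tr XY$. For matrices, $\norm{\cdot}$ is the operator norm and $\norm{\cdot}_F$ the Frobenius norm. For vectors, $\norm{\cdot}$ is the Euclidean norm.

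A vector $a\in\R^n$ has entries $a_{i,j}$ with $j\le n_i$. It is \emph{sorted} if it is nondecreasing within each block. We write $e^{a}$ for $e^{\diag(a)}$, and $\sigma(g)$ for the sorted vector of logarithms of the singular values of $g$. The orthogonal projection onto $U$ is $\pi_U$.

\subsection{Tensors and input models}

A \emph{tensor space} is a tensor product of at most $d$ spaces, each of which is some $\C^{n_i}$ or its dual. Let $V$ be a finite direct sum of tensor spaces, with the standard basis orthonormal. The matrix $e^a$ multiplies each basis vector by $e^{\ip{\omega,a}}$ for some weight $\omega\in\Z^n$ with $\norm{\omega}_1\le d$. For $x\in V$, let $\supp x$ be the set of weights of the nonzero coordinates of $x$.

The input is a nonzero integral $v\in V$, together with a bound $B\ge1$ on $\log\norm v$. It is given in one of two ways.
\begin{description}
\item[Explicit input.] All $N=\dim V$ coordinates of $v$ are listed.
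\item[Black-box input.] Let $W$ be a direct sum of spaces $\C^{n_i}$, their duals, and copies of the trivial representation, and let $N=\dim W$. We can evaluate a polynomial $f$ on $W$, of degree at most $d$ and with coefficients in $\cO$, at Gaussian rational points. The action is $(g\cdot f)(z)=f(g^{-1}z)$. We identify $f$ with its tuple of derivatives $v=(D^jf(0))_{j\le d}\in\bigoplus_j(W^*)^{\otimes j}$. This identification is $G$-equivariant, and
\begin{equation}\label{eq:polar}
\norm{v}^2=\sum_\alpha |c_\alpha|^2\,\alpha!\,|\alpha|!\qquad\text{for } f=\sum_\alpha c_\alpha z^\alpha.
\end{equation}
\end{description}
In both cases the \emph{input size} is $n+d+N+B$.

\begin{remark}
Black boxes cover every representation that can be evaluated. Let $\rho$ be a polynomial representation of $G$ with integer coefficients and let $x$ be an integral vector. Put $f(Z,y)=y^T\rho(Z)x$, where the rows of $Z$ are covectors and $G$ acts trivially on $y$. The map $x\mapsto f$ is injective and equivariant, so $x$ and $f$ have the same destabilizing subgroups. A rational representation becomes polynomial after a twist by determinants, which only shifts the parameter $\theta$ below.
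\end{remark}

\subsection{Filtrations}

\begin{definition}[Filtration]
For $g\in G$ and $a\in\R^n$, the \emph{filtration} $\xi=[g,a]$ is the family of subspaces
\[
(g^{(i)})^{-1}\operatorname{span}\{e_j: a_{i,j}\le s\}\subseteq\C^{n_i}\qquad(i\le k,\ s\in\R).
\]
We can always take $a$ sorted, and then call it the \emph{weights} of $\xi$. A \emph{jump} is a pair $(i,m)$ with $m<n_i$ whose \emph{gap} $\Delta_{i,m}=a_{i,m+1}-a_{i,m}$ is positive. Its subspace $U_{i,m}$ is spanned by the first $m$ columns of $(g^{(i)})^{-1}$. These subspaces form the \emph{flag} of $\xi$. The \emph{slope} of $v$ along $\xi$ is
\[
w(\xi)=\max_{\omega\in\supp(g\cdot v)}\ip{\omega,a}=\lim_{t\to\infty}\tfrac1t\log\norm{e^{ta}g\cdot v}.
\]
\end{definition}

Let $P(a)$ be the group of $p\in G$ with $p_{jl}=0$ whenever $a_j>a_l$, and let $L(a)$ be the centralizer of $\diag(a)$ in $G$. For $p\in P(a)$, the matrices $e^{ta}pe^{-ta}$ converge to an element of $L(a)$ as $t\to\infty$. Since $[g',a]=[g,a]$ exactly when $g'\in P(a)g$, the slope depends only on $\xi$. For sorted $a$, the group $P(a)$ contains all upper triangular matrices in $G$.

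\begin{definition}[Regularizer]
Let $0<\kappa\le1$. A \emph{$\kappa$-regularizer} is a function $\varphi(a)=\sum_{i,j}h_i(a_{i,j})$ such that $h_i(0)=0$, $|h_i'(0)|\le1/\kappa$, and $h_i'$ is a continuous piecewise linear function, given by rational data, with slopes in $[\kappa,1/\kappa]$. For $X\in\cH$ we put $\varphi(X)=\sum_i\tr h_i(X^{(i)})$.
\end{definition}

The problem we solve is
\begin{equation}\label{eq:opt}
\OPT=\min_{\xi=[g,a]}\ w(\xi)+\varphi(a).
\end{equation}
Kempf's problem is the case $h_i(t)=t^2/2-\theta_it$ with $\theta\in\Q^k$. Put $w_\theta(\xi)=w(\xi)-\sum_{i,j}\theta_ia_{i,j}$, and call $-w_\theta(\xi)/\norm a$ the \emph{speed} of $\xi$. The instability $\gamma$ is the largest speed, or $0$ if no speed is positive. Optimizing over the scale of $a$ shows that $\OPT=-\gamma^2/2$, and that a minimizer has $\norm a=\gamma$.

For $\theta=0$, we have $\gamma>0$ exactly on the null cone of $G$. If the scalar $t\in\GL(n_i)$ acts on $v$ by $t^{d_i}$, then $\theta_i=d_i/n_i$ gives the null cone of $\prod_i\SL(n_i)$. A filtration $[g,a]$ with positive speed and rational $a$ yields the destabilizing one-parameter subgroup $t\mapsto g^{-1}\diag(t^{-qa})g$, where $q$ clears the denominators of $a$. In the $\SL$ case one first subtracts from each block of $a$ its mean, which does not change $w_\theta$.

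\begin{lemma}[cf.\ \cite{Kempf}]\label{lem:unique}
Problem \eqref{eq:opt} has a unique minimizer $\xi^*$. Its weights $a^*$ are rational, and $\xi^*=[g_*,a^*]$ for some $g_*\in G$ such that $g_*$ and $g_*^{-1}$ are integral.
\end{lemma}
\begin{proof}
For fixed $g$ the objective is strongly convex in $a$. It depends on $g$ only through $\supp(g\cdot v)$, which takes finitely many values, so the minimum is attained. Any two flags have a common adapted basis. Hence two minimizers can be written as $[g,a]$ and $[g,a']$, and strong convexity gives $a=a'$.

For the optimal $g$, the vector $a$ is characterized by the condition that $-\nabla\varphi(a)$ is a convex combination of the weights that attain the slope. Fix those weights and the linear pieces of the $h_i'$ at $a^*$. The condition then defines a nonempty rational polyhedron in $a$ and the coefficients of the combination. This polyhedron has a rational point, so $a^*$ is rational.

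An automorphism of $\C$ over $\K$, applied to $g$, does not change $\supp(g\cdot v)$. By uniqueness it fixes each subspace of the flag, so these subspaces are defined over $\K$. As $\cO$ is a principal ideal domain, $\cO^{n_i}$ has a basis adapted to the flag. Take these bases as the columns of $g_*^{-1}$.
\end{proof}

\subsection{Potentials}

\begin{definition}[Potential]
Let $C\ge0$ and $\Lambda\ge1$. A function $F:G\to\R$ is a \emph{$(C,\Lambda)$-potential} for $v$ if the following hold for all $g\in G$.
\begin{enumerate}
\item $F(ug)=F(g)$ for all unitary $u\in G$.
\item $\bigl|F(g)-\log\norm{g\cdot v}\bigr|\le C$.
\item For $X\in\cH$, the second derivative of $t\mapsto F(e^{tX}g)$ lies in $[0,\Lambda\norm X^2]$. The first derivative at $t=0$ is $\ip{\nabla F(g),X}$ for some $\nabla F(g)\in\cH$ that does not depend on $X$.
\end{enumerate}
\end{definition}

For explicit input we use $F(g)=\log\norm{g\cdot v}$. This is a $(0,2d^2)$-potential: in an eigenbasis of $X$, the second derivative is twice the variance of a random variable bounded by $d\norm X$. Its gradient at a rational $g$ can be computed exactly in polynomial time. For black-box input we use the following, proved in Section~\ref{sec:bb}.

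\begin{theorem}\label{thm:bb}
Let $z$ be a standard complex Gaussian vector in $W$. Then $F(g)=\E\log|(g\cdot f)(z)|$ is a $(C,\Lambda)$-potential with $C$ and $\Lambda$ polynomial in $d$ and $N$. Given a rational $g$ and $\tau>0$, one can compute $\nabla F(g)$ to within $\tau$ in Frobenius norm, with failure probability at most $\tau$, in time polynomial in the input size, the bit size of $g$, and $1/\tau$.
\end{theorem}

\section{Algorithm and analysis}\label{sec:high}

\subsection{Warm-up: a repeated root of a binary form}

Let $f=\ell^mq$ be an integer binary form of degree $d$. Here $\ell$ is a primitive integer linear form that does not divide $q$, and $m>d/2$. Then $f$ is in the null cone of $\SL(2)$, and Kempf's flag is the line spanned by $\ell$. Factor $q=\prod_j\ell_j$ over $\C$. Up to an additive constant, the potential of Theorem~\ref{thm:bb} is
\[
F(g)=m\log\norm{g\ell}+\sum_j\log\norm{g\ell_j}.
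\]
For $g\in\SL(2)$ we have $\norm{g\ell}\norm{g\ell_j}\ge|\det(\ell,\ell_j)|$. The product of these determinants is the resultant of $\ell$ and $q$, a nonzero integer. Therefore
\begin{equation}\label{eq:warm}
F(g)\ge(2m-d)\log\norm{g\ell}.
\end{equation}

This inequality does two jobs. At $g=I$ it bounds the bit size of $\ell$. Now let $g$ have singular values $e^{\pm y}$, and suppose that $F(g)\le-(2m-d)y/2$. Then $\norm{g\ell}\le e^{-y/2}$, so $\ell$ makes an angle of $O(e^{-3y/2})$ with the direction that $g$ contracts. For polynomially large $y$, rounding that direction gives $\ell$.

In general, an invariant of a Levi subgroup plays the role of the resultant. Its degree may be exponential, but the algorithm never computes it.

\subsection{High-level description of algorithm}

From now on $\xi^*=[g_*,a^*]$ is as in Lemma~\ref{lem:unique}, and
\[
\lambda=-\nabla\varphi(a^*),\qquad c_0=\tfrac d2\log n.
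\]
Let $U\subseteq\C^{n_i}$ be a subspace of dimension $m$, and let $z$ be the wedge product of a basis of $U$. The \emph{excess} of $g$ on $U$ is
\[
\ex_U(g)=\log\frac{\norm{g^{(i)}z}}{\norm z}-\sum_{j\le m}\sigma_{i,j}(g)\ \ge0.
\]
If $U$ is defined over $\K$ and we use a basis of the lattice $U\cap\cO^{n_i}$, then $\hgt U=\log\norm z\ge0$ is the \emph{height} of $U$. The general form of \eqref{eq:warm} is as follows.

\begin{theorem}\label{thm:key}
For every $g\in G$,
\[
\log\norm{g\cdot v}\ \ge\ \ip{\lambda,\sigma(g)}+\kappa\sum_{(i,m)}\Delta_{i,m}\bigl(\hgt U_{i,m}+\ex_{U_{i,m}}(g)\bigr)-c_0,
\]
where the sum is over the jumps of $\xi^*$. Moreover, $w(\xi^*)=\ip{\lambda,a^*}$ and $\norm\lambda_1\le d$.
\end{theorem}

Taking $g=I$ bounds the bit size of the optimal flag.

\begin{corollary}\label{cor:height}
We have $\kappa\sum_{(i,m)}\Delta_{i,m}\hgt U_{i,m}\le B+c_0$.
\end{corollary}

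Next we need a group element at which Theorem~\ref{thm:key} is nearly tight. Algorithm~\ref{alg:descend} provides one. For Kempf's regularizer its direction is $X_t=\theta-\nabla F(g_t)$, so it is ordinary gradient descent. The freedom in Step~2 absorbs all sampling and rounding errors.

\begin{Algorithm}
Algorithm \textsc{Descend}$(F,\varphi,\delta,R)$:
\begin{description}
\item[Input:] A $(C,\Lambda)$-potential $F$, a $\kappa$-regularizer $\varphi$, $\delta\in(0,1]$, and an integer $R\ge1$.
\item[Output:] An element $g\in G$.
\item[Algorithm:] Set $M=(d+1/\kappa)/\kappa$, $\eta=1/\lceil\Lambda(M+1)^2/\delta\rceil$, $T=R/\eta$ and $g_0=I$. For $t=0,\dots,T-1$:
\end{description}
\begin{enumerate}
\item Let $X_t\in\cH$ be given by $X_t^{(i)}=(h_i')^{-1}\bigl(-\nabla F(g_t)^{(i)}\bigr)$.
\item Set $g_{t+1}=u_te^{\eta Y_t}g_t$ for any unitary $u_t\in G$ and any $Y_t\in\cH$ with $\norm{Y_t-X_t}_F\le\kappa\delta$.
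\end{enumerate}
\textbf{Output} $g_T$.
\caption{Descent on the potential.}\label{alg:descend}
\end{Algorithm}

\begin{theorem}\label{thm:descent}
The output $g$ of \textsc{Descend} satisfies
\[
\log\norm{g\cdot v}+R\,\varphi(\sigma(g)/R)\le R(\OPT+\delta)+B+2C.
\]
\end{theorem}

Let $S_{i,m}(g)$ be the span of the right singular vectors of $g^{(i)}$ for its $m$ smallest singular values. The two theorems above combine to give the following.

\begin{theorem}\label{thm:close}
Let $\delta=\kappa\eps^2/512$ and $R\ge(B+2C+c_0)/\delta$. The output $g$ of \textsc{Descend} satisfies $\norm{\sigma(g)/R-a^*}\le\eps/\sqrt{128}$. For each jump of $\xi^*$ with $\Delta_{i,m}\ge\eps/2$,
\[
\norm{\pi_{U_{i,m}}-\pi_{S_{i,m}(g)}}\le e^{-\eps R/3}.
\]
\end{theorem}

The weights are thus found only approximately, while the error in the subspaces decays exponentially in $R$. This leads to Algorithm~\ref{alg:round} and our main theorem.

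\begin{Algorithm}
Algorithm \textsc{RoundFlag}$(v,\varphi,\eps)$:
\begin{description}
\item[Input:] An explicit or black-box vector $v$, a $\kappa$-regularizer $\varphi$, and $\eps\in(0,1)$.
\item[Output:] A filtration $\hat\xi$ defined over $\K$.
\item[Algorithm:] Set $\delta=\kappa\eps^2/512$, $H=\lceil2(B+c_0)/(\kappa\eps)\rceil$, $Q=8^H$, and
\[
R=\bigl\lceil\max\{(B+2C+c_0)/\delta,\ 7(2H+1)/\eps\}\bigr\rceil.
\]
\end{description}
\begin{enumerate}
\item Let $g$ be the output of \textsc{Descend}$(F,\varphi,\delta,R)$.
\item Compute a sorted rational $y$ with $\norm{y-\sigma(g)/R}_\infty\le\eps/16$. Select the pairs $(i,m)$ with $y_{i,m+1}-y_{i,m}\ge3\eps/4$.
\item For each selected pair, compute the entries of $\pi_{S_{i,m}(g)}$ to within $1/(8Q^2)$. Round their real and imaginary parts to the nearest fractions with denominator at most $Q$. Let $\hat U_{i,m}$ be the image of the rounded matrix.
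\item The selected pairs cut each block into runs of indices. On each run, let $\hat a$ equal the first entry of $y$ in that run.
\item \textbf{Output} the filtration $\hat\xi$ with flag $(\hat U_{i,m})$ and weights $\hat a$.
\end{enumerate}
\caption{Computing the optimal flag.}\label{alg:round}
\end{Algorithm}

\begin{theorem}\label{thm:main}
\textsc{RoundFlag} takes a number of bit operations polynomial in the input size, the description length of $\varphi$, $1/\kappa$ and $1/\eps$. Its output has the following properties.
\begin{enumerate}
\item Every subspace in the flag of $\hat\xi$ belongs to the flag of $\xi^*$. Every subspace in the flag of $\xi^*$ with gap at least $\eps$ belongs to the flag of $\hat\xi$.
\item $\norm{\hat a-a^*}_\infty\le n\eps$.
\item $w(\hat\xi)+\varphi(\hat a)\le\OPT+2dn\eps+n^3\eps^2/(2\kappa)$.
\end{enumerate}
For explicit input the algorithm is deterministic. For black-box input it succeeds with probability at least $1-\eps$.
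\end{theorem}

\begin{corollary}\label{cor:nullcone}
Given $v$, $\theta\in\Q^k$ and $\eps\in(0,1)$, one can approximate $\gamma$ to within $\eps$ and, if $\gamma\ge\eps$, find a filtration over $\K$ with rational weights and speed at least $(1-\eps)\gamma$. The time is polynomial in the input size, the bit size of $\theta$, $\norm\theta_\infty$ and $1/\eps$. Randomness is needed only for black-box input.
\end{corollary}

\section{The lower bound on the norm}\label{sec:key}

Let $\xi=[\bar g,a]$ be a filtration with $a$ sorted and rational. In this section $\lambda=-\nabla\varphi(a)$. Put $\bar v=\bar g\cdot v$, and let $\vtop$ consist of the coordinates of $\bar v$ with $\ip{\omega,a}=w(\xi)$.

The group $L=L(a)$ is a product of general linear groups, one for each set of equal entries within a block of $a$. On each such set $\beta$, the vector $\lambda$ has a constant value $\lambda_\beta$. For $\ell\in L$ put $\chi(\ell)=\prod_\beta|\det\ell_\beta|^{\lambda_\beta}$.

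\begin{definition}[Stationary filtration]
We call $\xi$ \emph{stationary} if
\begin{equation}\label{eq:stat}
\max_{\omega\in\supp(\ell\cdot\vtop)}\ip{\omega,b}\ \ge\ \ip{\lambda,b}\qquad\text{for all }\ell\in L,\ b\in\R^n.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:stat}
The minimizer $\xi^*$ is stationary. Every stationary $\xi$ satisfies $w(\xi)=\ip{\lambda,a}$ and $\norm\lambda_1\le d$.
\end{lemma}
\begin{proof}
Let $\xi=\xi^*$, and compare it with $[\ell\bar g,a+sb]$ for small $s>0$. The group $L$ preserves the grading of $V$ by $\ip{\omega,a}$. So the new slope is $w(\xi)$ plus $s$ times the left side of \eqref{eq:stat}. The regularizer changes by $-s\ip{\lambda,b}+o(s)$, and minimality gives \eqref{eq:stat}.

For the second claim take $\ell=I$. The choices $b=\pm a$ give $w(\xi)=\ip{\lambda,a}$, and general $b$ gives $\ip{\lambda,b}\le d\norm b_\infty$.
\end{proof}

We use two classical theorems. The Hilbert--Mumford criterion \cite{MFK} says that if no one-parameter subgroup of a reductive group drives a vector to zero, then some homogeneous invariant of positive degree is nonzero on that vector. The first fundamental theorem \cite{Weyl} says that the $\SL(m)$-invariant functionals on a tensor product of copies of $\C^m$ and its dual are spanned by \emph{complete contractions}. These are products of pairings of a vector with a covector, and of determinants of $m$ vectors or of $m$ covectors.

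\begin{lemma}\label{lem:levi}
If $\xi$ is stationary, there is a constant $c$ with $\norm{\ell\cdot\vtop}\ge e^{-c}\chi(\ell)$ for all $\ell\in L$. If $\bar v$ is integral, we may take $c=c_0$.
\end{lemma}
\begin{proof}
Choose an integer $q\ge1$ with $q\lambda\in\Z^n$, and let $\psi(\ell)=\prod_\beta(\det\ell_\beta)^{q\lambda_\beta}$. Let $L$ act on $V^{\otimes q}$ twisted by $\psi^{-1}$. Each one-parameter subgroup of $L$ is conjugate in $L$ to a diagonal one, so by \eqref{eq:stat} none of them drives $\vtop^{\otimes q}$ to zero. Hence a homogeneous invariant of some degree $s\ge1$ is nonzero on it. Polarizing this invariant, and putting $D=qs$, we get a linear functional $\Psi$ on $V^{\otimes D}$ with
\begin{equation}\label{eq:Psi}
\Psi(\ell\cdot x)=\psi(\ell)^s\,\Psi(x)\quad\text{for all }\ell\in L,\ x\in V^{\otimes D},\qquad\Psi(\vtop^{\otimes D})\ne0.
\end{equation}

Split each $\C^{n_i}$ according to the factors of $L$. Then $V^{\otimes D}$ becomes an orthogonal sum of tensor spaces for $L$, each with at most $dD$ factors. Apply the first fundamental theorem to each summand and each factor of $L$. It shows that $\Psi$ is a linear combination of complete contractions, each supported on one summand. Every contraction transforms by a character of $L$, so only those with character $\psi^s$ are needed. One of them is nonzero on $\vtop^{\otimes D}$, and we may assume that $\Psi$ is this contraction.

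The coefficients of $\Psi$ are now $0$ and $\pm1$. A pairing on $\C^m$ has two indices and norm $\sqrt m$. A determinant has $m$ indices and norm $\sqrt{m!}\le m^{m/2}$. So $\norm\Psi\le n^{dD/2}$, and \eqref{eq:Psi} gives
\[
\chi(\ell)^D\,|\Psi(\vtop^{\otimes D})|=|\Psi((\ell\cdot\vtop)^{\otimes D})|\le n^{dD/2}\norm{\ell\cdot\vtop}^D.
\]
Take $D$-th roots. If $\bar v$ is integral, then $\Psi(\vtop^{\otimes D})$ is a nonzero element of $\cO$, and its absolute value is at least $1$.
\end{proof}

For $1\le m\le n_i$, let $z_{i,m}$ be the wedge product of the first $m$ columns of $(\bar g^{(i)})^{-1}$, and let $U_{i,m}$ be their span. Put $\lambda_{i,n_i+1}=0$.

\begin{lemma}\label{lem:busemann}
If $\xi$ is stationary and $c$ is as in Lemma~\ref{lem:levi}, then for all $g\in G$,
\begin{equation}\label{eq:busemann}
\log\norm{g\cdot v}\ge\ip{\lambda,\sigma(g)}+\sum_i\sum_{m=1}^{n_i}(\lambda_{i,m}-\lambda_{i,m+1})\bigl(\log\norm{z_{i,m}}+\ex_{U_{i,m}}(g)\bigr)-c.
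\end{equation}
\end{lemma}
\begin{proof}
Write $g\bar g^{-1}=up$ with $u$ unitary and $p$ upper triangular, and let $\ell=\lim_{t\to\infty}e^{ta}pe^{-ta}\in L$. As $t\to\infty$,
\[
e^{-tw(\xi)}e^{ta}p\cdot\bar v=(e^{ta}pe^{-ta})\cdot\bigl(e^{-tw(\xi)}e^{ta}\cdot\bar v\bigr)\longrightarrow\ell\cdot\vtop.
\]
So $\ell\cdot\vtop$ is the part of $p\cdot\bar v$ on the coordinates with $\ip{\omega,a}=w(\xi)$. By Lemma~\ref{lem:levi},
\[
\log\norm{g\cdot v}=\log\norm{p\cdot\bar v}\ge\log\norm{\ell\cdot\vtop}\ge\sum_{i,j}\lambda_{i,j}\log|p^{(i)}_{jj}|-c.
\]
On the other hand,
\[
\sum_{j\le m}\log|p^{(i)}_{jj}|=\log\norm{g^{(i)}z_{i,m}}=\sum_{j\le m}\sigma_{i,j}(g)+\log\norm{z_{i,m}}+\ex_{U_{i,m}}(g).
\]
Summation by parts gives \eqref{eq:busemann}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Take $\bar g=g_*$. Then $\bar v$ is integral, so \eqref{eq:busemann} holds with $c=c_0$. The terms with $m=n_i$ vanish, because $|\det g_*^{(i)}|=1$ and the excess on the whole space is zero. For $m<n_i$, the coefficient $\lambda_{i,m}-\lambda_{i,m+1}=h_i'(a^*_{i,m+1})-h_i'(a^*_{i,m})$ is zero unless $(i,m)$ is a jump. At a jump it is at least $\kappa\Delta_{i,m}$, and $\log\norm{z_{i,m}}=\hgt U_{i,m}$. The last two claims follow from Lemma~\ref{lem:stat}.
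\end{proof}

We will also need the converse of Lemma~\ref{lem:stat}.

\begin{corollary}\label{cor:converse}
A stationary filtration is equal to $\xi^*$.
\end{corollary}
\begin{proof}
By \eqref{eq:busemann}, $\log\norm{g\cdot v}\ge\ip{\lambda,\sigma(g)}-c'$ for some constant $c'$. Let $\xi'=[g',a']$ with $a'$ sorted, and take $g=e^{ta'}g'$. Then $\sigma(g)=ta'+O(1)$, so $w(\xi')\ge\ip{\lambda,a'}$. Since $\nabla\varphi(a)=-\lambda$,
\[
w(\xi')+\varphi(a')\ge\ip{\lambda,a'}+\varphi(a')\ge\ip{\lambda,a}+\varphi(a)=w(\xi)+\varphi(a).\qedhere
\]
\end{proof}

\section{Analysis of \textsc{Descend}}\label{sec:descent}

At every point, some direction is at least as good as $\xi^*$.

\begin{lemma}\label{lem:direction}
For every $g\in G$, we have $\norm{\nabla F(g)}\le d$ and $\min_{X\in\cH}\ip{\nabla F(g),X}+\varphi(X)\le\OPT$.
\end{lemma}
\begin{proof}
The function $t\mapsto F(e^{tX}g)$ is convex and stays within $C$ of $\log\norm{e^{tX}g\cdot v}$. Hence
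\[
\ip{\nabla F(g),X}\le\lim_{t\to\infty}\tfrac1t\log\norm{e^{tX}g\cdot v}\le d\norm X.
\]
Taking $X$ to be plus or minus a rank-one projection gives the first claim.

Write $g_*g^{-1}=pu$ with $p$ upper triangular and $u$ unitary, and let $X=u^\dagger\diag(a^*)u$. Then $\norm{e^{tX}g\cdot v}=\norm{e^{ta^*}p^{-1}g_*\cdot v}$, so the limit above is $w(\xi^*)$. Also $\varphi(X)=\varphi(a^*)$.
\end{proof}

We use two facts from \cite{Bhatia}. A $K$-Lipschitz real function is $K$-Lipschitz on Hermitian matrices in the Frobenius norm. And $\sigma(g'g)$ is majorized by $\sigma(g')+\sigma(g)$ in each block, by the Gelfand--Naimark theorem.

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
The function $X\mapsto\ip{\nabla F(g_t),X}+\varphi(X)$ is convex. Its gradient is $(1/\kappa)$-Lipschitz and vanishes at $X_t$. By Lemma~\ref{lem:direction},
\[
\ip{\nabla F(g_t),Y_t}+\varphi(Y_t)\le\OPT+\frac{(\kappa\delta)^2}{2\kappa}\le\OPT+\frac\delta2.
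\]
The same lemma gives $\norm{X_t}\le M$, so $\norm{Y_t}\le M+1$. By the bound on the second derivative and the choice of $\eta$,
\[
F(g_{t+1})=F(e^{\eta Y_t}g_t)\le F(g_t)+\eta\ip{\nabla F(g_t),Y_t}+\eta\delta/2.
\]
Combining these and summing over $t$,
\[
F(g_T)+\eta\sum_{t<T}\varphi(Y_t)\le F(I)+R(\OPT+\delta).
\]

Let $y_t$ be the sorted spectrum of $Y_t$. Then $\sigma(g_T)/R$ is majorized by $\frac1T\sum_ty_t$ in each block. As $\varphi$ is convex and symmetric in each block,
\[
R\,\varphi(\sigma(g_T)/R)\le\frac RT\sum_t\varphi(y_t)=\eta\sum_t\varphi(Y_t).
\]
Finally, $F(I)\le B+C$ and $F(g_T)\ge\log\norm{g_T\cdot v}-C$.
\end{proof}

\section{Rounding approximate flags}\label{sec:round}

\subsection{Stability of the singular subspaces}

\begin{lemma}\label{lem:angle}
Let $U\subseteq\C^{n_i}$ have dimension $m<n_i$, and let $S=S_{i,m}(g)$. Then
\[
\norm{\pi_U-\pi_S}\le\exp\bigl(\ex_U(g)-\sigma_{i,m+1}(g)+\sigma_{i,m}(g)\bigr).
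\]
\end{lemma}
\begin{proof}
Let $z$ be the wedge product of an orthonormal basis of $U$. Let $z_J$ be its coordinates with respect to the right singular vectors of $g^{(i)}$, indexed by $m$-subsets $J$. For $J_0=\{1,\dots,m\}$, the number $|z_{J_0}|$ is the product of the cosines of the principal angles between $U$ and $S$. The sine of the largest of these angles is $\norm{\pi_U-\pi_S}$. Hence $\sum_{J\ne J_0}|z_J|^2\ge\norm{\pi_U-\pi_S}^2$.

Write $\sigma(J)=\sum_{j\in J}\sigma_{i,j}(g)$. For $J\ne J_0$ we have $\sigma(J)-\sigma(J_0)\ge\sigma_{i,m+1}(g)-\sigma_{i,m}(g)$. The lemma follows from
\[
e^{2\ex_U(g)}=\sum_J|z_J|^2e^{2(\sigma(J)-\sigma(J_0))}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:close}]
Let $x=\sigma(g)/R$. Combine Theorems~\ref{thm:key} and~\ref{thm:descent}, drop the heights, and use $\OPT=\ip{\lambda,a^*}+\varphi(a^*)$. This gives
\[
\bigl[\varphi(x)-\varphi(a^*)+\ip{\lambda,x-a^*}\bigr]+\frac\kappa R\sum_{(i,m)}\Delta_{i,m}\ex_{U_{i,m}}(g)\le\delta+\frac{B+2C+c_0}R\le\frac{\kappa\eps^2}{256}.
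\]
Since $\lambda=-\nabla\varphi(a^*)$, the bracket is at least $\frac\kappa2\norm{x-a^*}^2$. All terms on the left are nonnegative, so $\norm{x-a^*}\le\eps/\sqrt{128}$. In particular, each difference $x_{i,m+1}-x_{i,m}$ is within $\eps/8$ of the corresponding difference for $a^*$.

If $\Delta_{i,m}\ge\eps/2$, it follows that $\sigma_{i,m+1}(g)-\sigma_{i,m}(g)\ge3\eps R/8$. The displayed inequality also gives $\ex_{U_{i,m}}(g)\le\eps R/128$. Now apply Lemma~\ref{lem:angle}.
\end{proof}

\subsection{Proof of correctness of \textsc{RoundFlag}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:close}, each difference $y_{i,m+1}-y_{i,m}$ is within $\eps/4$ of the corresponding difference for $a^*$. So every jump with gap at least $\eps$ is selected, and every selected pair is a jump with gap at least $\eps/2$.

Let $U$ be the subspace at a selected jump. By Corollary~\ref{cor:height}, $\hgt U\le H$. If the columns of $Z$ are a basis of $U\cap\cO^{n_i}$, then $\pi_U=Z(Z^\dagger Z)^{-1}Z^\dagger$. The number $\det Z^\dagger Z=e^{2\hgt U}$ is a positive integer at most $Q$. So the real and imaginary parts of the entries of $\pi_U$ are fractions with denominator at most $Q$. Distinct fractions of this kind differ by at least $1/Q^2$.

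By the choice of $R$, we have $e^{-\eps R/3}\le1/(8Q^2)$. Hence the entries computed in Step~3 are within $1/(4Q^2)$ of those of $\pi_U$, and rounding returns $\pi_U$. This proves the first item.

Within a run, consecutive entries of $a^*$ differ by less than $\eps$. Also $\norm{y-a^*}_\infty\le\eps$. This proves the second item.

By the first item, $\hat\xi=[g_*,\hat a]$. So $w(\hat\xi)\le w(\xi^*)+dn\eps$. Using $\norm\lambda_1\le d$,
\[
\varphi(\hat a)\le\varphi(a^*)-\ip{\lambda,\hat a-a^*}+\frac{\norm{\hat a-a^*}^2}{2\kappa}\le\varphi(a^*)+dn\eps+\frac{n^3\eps^2}{2\kappa}.
\]
This proves the third item.

The parameters $T$, $R$ and $\log Q$ are polynomially bounded. Appendix~\ref{sec:finite} shows that each step takes polynomially many bit operations, and bounds the failure probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nullcone}]
Run \textsc{RoundFlag} with $h_i(t)=t^2/2-\theta_it$. Choose its accuracy parameter polynomially small, so that $\norm{\hat a-a^*}\le\eps/2$ and the error in the third item is at most $\eps^3/2$. Then $\norm{\hat a}$ approximates $\gamma=\norm{a^*}$. If $\gamma\ge\eps$, then
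\[
-w_\theta(\hat\xi)\ge\tfrac12\bigl(\gamma^2-\eps^3+\norm{\hat a}^2\bigr)\ge\norm{\hat a}\sqrt{\gamma^2-\eps^3}\ge(1-\eps)\gamma\norm{\hat a}.\qedhere
\]
\end{proof}

\section{A potential for black-box polynomials}\label{sec:bb}

We need two known results. First, for a nonzero polynomial $f$ on $\C^N$, let $\mathcal R_f(x)$ be the average of $\log|f|$ over the torus $\{|z_j|=e^{x_j}\}$. This \emph{Ronkin function} is convex on $\R^N$ \cite{PR}. Second, Carbery and Wright \cite{CW} proved that a nonzero real polynomial $p$ of degree at most $D$ in standard Gaussian variables satisfies
\[
\Pr\bigl[|p|\le s\,(\E p^2)^{1/2}\bigr]\le c_1D\,s^{1/D}\qquad(s>0),
\]
where $c_1$ is an absolute constant.

\begin{proof}[Proof of Theorem~\ref{thm:bb}]
Write $f_g=g\cdot f$ and $\norm{f_g}_2^2=\E|f_g(z)|^2$. Unitary invariance of $F$ follows from that of the Gaussian measure.

\emph{Comparison with the norm.} We have $\E|z^\alpha|^2=\alpha!$, and distinct monomials are orthogonal. So \eqref{eq:polar} gives
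\[
\norm{f_g}_2\le\norm{g\cdot v}\le\sqrt{d!}\,\norm{f_g}_2.
\]
Let $\phi(z)=\log(|f_g(z)|/\norm{f_g}_2)$. Apply the Carbery--Wright inequality and Markov's inequality to $|f_g|^2$, a real polynomial of degree at most $2d$. For $t\ge0$ this gives
\begin{equation}\label{eq:tails}
\Pr[\phi\le-t]\le2c_1d\,e^{-t/d},\qquad\Pr[\phi\ge t]\le e^{-2t}.
\end{equation}
Thus $\E\phi^4=O(d^5)$, uniformly in $g$. Since $F(g)=\log\norm{f_g}_2+\E\phi$, we may take $C=O(d^2)$.

\emph{Convexity.} An element $X\in\cH$ acts on $W$ as a Hermitian matrix $X_W$ with $\norm{X_W}\le\norm X$. We have $F(e^{tX}g)=\E\log|f_g(e^{-tX_W}z)|$. Choose orthonormal coordinates in which $X_W$ is diagonal, and condition on the moduli $|z_j|$. The conditional expectation is the Ronkin function of $f_g$ along a line, so it is convex in $t$.

\emph{Derivatives.} The vector $e^{-tX_W}z$ has density $\pi^{-N}\exp\bigl(2t\tr X_W-\norm{e^{tX_W}z}^2\bigr)$. For small $t$, its ratio to the standard density and the first two $t$-derivatives of that ratio are dominated by a square-integrable function. So we may differentiate under the integral. With $S_X=2\tr X_W-2z^\dagger X_Wz$, we get at $t=0$
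\[
\frac{d}{dt}F(e^{tX}g)=\E[S_X\,\phi],\qquad\frac{d^2}{dt^2}F(e^{tX}g)=\E\bigl[(S_X^2-4z^\dagger X_W^2z)\,\phi\bigr].
\]
Here $\phi$ may stand in for $\log|f_g|$ because both multipliers have mean zero. The first expression is linear in $X$. By Cauchy--Schwarz, the second is $O(N^2d^{5/4})\norm X^2$. The bound is uniform in $g$, so it holds for all $t$.

\emph{Estimating the gradient.} Let $z'$ be an independent copy of $z$. The random variable
\[
S_X(z)\bigl(\log|f(g^{-1}z)|-\log|f(g^{-1}z')|\bigr)=S_X(z)\bigl(\phi(z)-\phi(z')\bigr)
\]
has mean $\ip{\nabla F(g),X}$. For $\norm X\le1$, its variance is polynomial in $d$ and $N$. We average polynomially many copies for each $X$ in an orthonormal basis of $\cH$, and apply Chebyshev's inequality.

It remains to replace the samples by rational points. By \eqref{eq:tails} and Gaussian tail bounds, with probability at least $1-\tau/2$ every sample satisfies $\norm z\le K$ and $|f_g(z)|\ge e^{-K}\norm{f_g}_2$, for a polynomially bounded $K$. Every coefficient of $f_g$ is at most $\norm{f_g}_2$ in absolute value. So $f_g/\norm{f_g}_2$ has Lipschitz constant $e^{O(d\log(dNK))}$ on the ball of radius $K+1$. It therefore suffices to generate each sample to polynomially many bits. The black box then evaluates $f$ exactly at the resulting points $g^{-1}z$.
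\end{proof}

\section{Application to slice rank}\label{sec:slice}

Let $d\ge2$, and let $v$ be a nonzero tensor, or tuple of tensors, in $\C^{n_1}\otimes\dots\otimes\C^{n_d}$. A \emph{cover} is a tuple of subspaces $U_i\subseteq\C^{n_i}$ such that each tensor in $v$ lies in
\[
\sum_{i=1}^d\C^{n_1}\otimes\dots\otimes U_i\otimes\dots\otimes\C^{n_d}.
\]
Its \emph{size} is $\sum_i\dim U_i$. For one tensor, the least size of a cover is the slice rank, and a cover yields a decomposition by a change of basis. For a tuple of matrices, the least size is the noncommutative rank \cite{FoR}, and the annihilator of $U_2$ in a smallest cover is a maximally shrunk subspace.

For a form $f\in\Sym^d\C^n$, acted on by $\GL(n)$, a cover is a space $U\subseteq\C^n$ of linear forms that generates an ideal containing $f$. Its size is $\dim U$.

\subsection{Finding a small cover}

\begin{theorem}\label{thm:slice}
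Let $v$ be integral, and let $r$ be the least size of a cover over $\C$. In polynomial time one can find a cover defined over $\K$, of size at most $dr/2$ for tensors and at most $dr$ for forms. The algorithm is deterministic for explicit input, and succeeds with probability at least $2/3$ for black-box input.
\end{theorem}
\begin{proof}
We try each value $r\le n$ and return the smallest candidate that is a cover. Candidates are checked by linear algebra, or by evaluating the black box at a random point of the annihilator. So assume that $r$ is correct.

\emph{Finding a fractional cover.} Put $\alpha=1/(2d)$, $\rho=r+\alpha$ and $\mu=\alpha/(4n)$. Let $\zeta(x)$ be $0$ for $x\le0$, be $x^2/(2\mu)$ for $0\le x\le\mu$, and be $x-\mu/2$ for $x\ge\mu$. Then $x^+-\mu/2\le\zeta(x)\le x^+$, where $x^+=\max(x,0)$. In every block use
\[
h(t)=\frac{\zeta(-t)}\rho+\frac{\alpha t^2}{2\rho r}.
\]
This defines a $\kappa$-regularizer with $1/\kappa$ polynomial in $n$ and $d$.

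Give weight $-1$ to the subspaces of a smallest cover and weight $0$ to complements. This filtration has slope at most $-1$, so
\[
\OPT\le-1+\frac r\rho+\frac\alpha{2\rho}=-\frac\alpha{2\rho}.
\]
By Theorem~\ref{thm:main} with polynomially small $\eps$, we find $\hat\xi=[\hat g,\hat a]$ with $\hat g$ over $\K$ and $w(\hat\xi)+\varphi(\hat a)\le-\alpha/(4\rho)$. Let $x=(-\hat a)^+$, taken entrywise. Then $\varphi(\hat a)\ge(\norm x_1-\alpha/8)/\rho$, and hence
\[
w(\hat\xi)<-\norm x_1/\rho.
\]
In particular $x\ne0$, since $\hat a\ge0$ would give $w(\hat\xi)\ge0$. Rescale $x$ so that $\norm x_1=\rho$. Then for every nonzero coordinate of $\hat g\cdot v$, the entries of $x$ at its $d$ indices sum to at least $1$.

\emph{Rounding.} For a form, let $U$ be spanned by the columns of $\hat g^{-1}$ with $x_j\ge1/d$. This is a cover of size at most $d\rho=dr+1/2$, and so of size at most $dr$.

For tensors we follow Lov\'asz \cite{Lovasz}. Let $s$ be uniform in $[0,1]$. The pair $(s,1-s)$ has uniform entries with sum $1$. The triple that equals $(s,s+\frac12,1-2s)$ for $s<\frac12$, and $(s,s-\frac12,2-2s)$ otherwise, has uniform entries with sum $\frac32$. Concatenate pairs and at most one triple, and multiply by $2/d$. This gives thresholds $\tau_1,\dots,\tau_d$, each uniform in $[0,2/d]$, with sum $1$.

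Let $U_i$ be spanned by the columns of $(\hat g^{(i)})^{-1}$ with $x_{i,j}\ge\tau_i$. Every nonzero coordinate of $\hat g\cdot v$ has an index that meets its threshold, so $(U_i)$ is a cover. Its expected size is at most $d\rho/2=dr/2+1/4$. The size is a piecewise constant function of $s$ with $O(n)$ breakpoints, so we can find the best $s$. The resulting size is an integer at most $dr/2+1/4$, and hence at most $dr/2$.
\end{proof}

\subsection{Exact recovery of generic decompositions}

Call a tensor \emph{semistable} if it is outside the null cone of the product of the special linear groups of its factors. Suppose $T\in(\C^n)^{\otimes d}$ has a cover $(U_1,\dots,U_d)$. Reducing $T$ modulo $U_j$ in every factor $j\ne i$ gives a tensor
\[
T_i\in U_i\otimes\bigotimes_{j\ne i}\C^n/U_j.
\]
Similarly, a form $f=\sum_j\ell_jq_j$ with cover $U=\operatorname{span}(\ell_j)$ gives $f_0=\sum_j\ell_j\otimes(q_j\bmod U)\in U\otimes\Sym^{d-1}(\C^n/U)$.

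\begin{theorem}\label{thm:generic}
Let $d\ge3$ and $1\le r<n/d$.
\begin{enumerate}
\item Let $T$ be an integral tensor with a cover in which every $U_i$ has dimension $r$. If all $T_i$ are semistable, then $U_1,\dots,U_d$ can be computed from $T$ in polynomial time.
\item Let $f$ be an integral form with a cover $U$ of dimension $r$. If $f_0$ is semistable for $\SL(U)\times\SL(\C^n/U)$, then $U$ can be computed from $f$ in polynomial time.
\end{enumerate}
Randomness is needed only for black-box input. In each case, the hypothesis holds on a nonempty Zariski open subset of the tensors or forms with the given cover.
\end{theorem}
\begin{proof}
Take $\varphi(a)=\norm a^2/2$, so that $\lambda=-a$. For the first item, let $\xi$ have flag $(U_i)$. Choose its weights so that $\lambda$ equals $1/(dr)$ on each $U_i$ and $(d-1)/(d(n-r))$ on each quotient. The gap is
\[
\frac{n-dr}{dr(n-r)}\ge\frac1{n^2}.
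\]
In an adapted basis, every nonzero coordinate of $T$ has an index in some $U_i$. The slope is attained by those with exactly one such index, so $\vtop=T_1+\dots+T_d$.

Let $\ell\in L$ and $b\in\R^{dn}$. Let $p_i$ and $p_i'$ be the means of $b$ over the coordinates of $U_i$ and of $\C^n/U_i$. As $\ell\cdot T_i$ is semistable, some weight $\omega$ in its support has $\ip{\omega,b}\ge p_i+\sum_{j\ne i}p_j'$. The average of the right side over $i$ is $\ip{\lambda,b}$. So $\xi$ is stationary, and $\xi=\xi^*$ by Corollary~\ref{cor:converse}. \textsc{RoundFlag} with $\eps=1/n^2$ therefore returns its flag.

For the second item, let $\lambda$ equal $1/r$ on $U$ and $(d-1)/(n-r)$ on the quotient. The gap is $(n-dr)/(r(n-r))\ge1/n^2$, the top part is $f_0$, and stationarity follows in the same way.

Semistability is an open condition, and the components $T_i$ and $f_0$ can be prescribed freely. So one example of each suffices. Let $m=n-r\ge r$ and let $\varrho$ be a primitive $m$-th root of unity. Consider
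\[
\sum_{s=1}^r\sum_{j\in\Z/m}e_s\otimes e_{j+s}\otimes e_j\otimes\dots\otimes e_j\qquad\text{and}\qquad\sum_{s=1}^r\sum_{j\in\Z/m}\varrho^{sj}\,y_s\otimes x_j^{d-1}.
\]
For $d\ge3$, the marginals of both are multiples of the identity. So the identity is a critical point of the convex function $\log\norm{g\cdot v}$ on the special linear groups, and both are semistable.
\end{proof}

\subsection{The factor $d/2$ is optimal}

Assuming the Unique Games Conjecture, for all $d\ge3$ and $\eps>0$ it is NP-hard to approximate the vertex cover number of a $d$-partite $d$-uniform hypergraph, with the partition given, within a factor $d/2-\eps$ \cite{GSS}. We transfer this bound to slice rank.

\begin{theorem}\label{thm:hard}
Fix $d\ge3$ and $\eps>0$. There is a randomized polynomial-time algorithm that maps a $d$-partite $d$-uniform hypergraph with vertex cover number $\tau$ to an integer $M$ and an explicit integer $d$-tensor $T$. With probability at least $2/3$, the slice rank of $T$ lies between $(1-\eps)M\tau$ and $M\tau$.
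\end{theorem}
\begin{proof}
Let each part have $n$ vertices, and replace each vertex by a block of $M$ coordinates. For each edge, fill the corresponding $M\times\dots\times M$ block of $T$ with independent random integers. Set all other entries to zero. A vertex cover gives a cover of size $M\tau$.

For the lower bound, describe the annihilator of each subspace $U_i$ as the column space of an $nM\times nM$ matrix $Y_i$. For a vertex $u$ in part $i$, let $p_u$ be the rank of the rows of $Y_i$ in block $u$. Then $\sum_i\dim U_i\ge\sum_u(M-p_u)$. Call $Y=(Y_i)$ \emph{bad} if $\prod_{u\in e}p_u>d(nM)^2$ for some edge $e$. This is an open condition.

For fixed $Y$, the requirement that $T$ vanish on the product of the column spaces is linear in $T$. On the block of an edge $e$ alone, this linear map has rank $\prod_{u\in e}p_u$. The space of all $Y$ has dimension $d(nM)^2$. So the pairs $(Y,T)$ with $Y$ bad and $T$ vanishing on $Y$ form a set of dimension smaller than that of the space of tensors $T$.

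This set is open in a variety cut out by equations of degree $d+1$ in some polynomial number $D$ of variables. By the B\'ezout inequality \cite{Heintz}, its closure has degree at most $(d+1)^D$. Its projection to the space of tensors therefore lies in a hypersurface of at most that degree. By the Schwartz--Zippel lemma, entries with $O(D\log d)$ random bits avoid this hypersurface with probability at least $2/3$.

In that event no cover of $T$ is bad. So for every cover, each edge contains a vertex with $p_u\le(dn^2M^2)^{1/d}$. Since $d\ge3$, this is at most $\eps M$ for a polynomially large $M$. These vertices form a vertex cover, and hence $\sum_i\dim U_i\ge(1-\eps)M\tau$.
\end{proof}

\appendix
\section{Finite precision}\label{sec:finite}

An eigendecomposition of a rational Hermitian matrix can be computed with error $2^{-b}$ in time polynomial in $b$ and the bit size of the matrix; see, for example, \cite{PC}. The same then holds for the Lipschitz matrix functions used below, and for spectral projections at gaps of size at least $2^{-b}$.

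\subsubsection*{Implementation of \textsc{Descend}}

Suppose $g_t$ has Gaussian rational entries, and let $\tau=\kappa\delta$. One iteration proceeds as follows.
\begin{enumerate}
\item Compute $A\in\cH$ with $\norm{A-\nabla F(g_t)}_F\le\kappa\tau/2$. Define $X'$ from $A$ as $X_t$ is defined from $\nabla F(g_t)$. Since $(h_i')^{-1}$ is $(1/\kappa)$-Lipschitz, $\norm{X'-X_t}_F\le\tau/2$. In particular $\eta\norm{X'}\le1$.
\item Let $g_{t+1}$ be an entrywise approximation of $e^{\eta X'}g_t$ with $b$ bits after the binary point.
\end{enumerate}
By induction, $\norm{g_t}$ and $\norm{g_t^{-1}}$ are at most $e^{R(M+1)}$. So a fixed polynomial $b$ ensures that $S=g_{t+1}g_t^{-1}$ satisfies $\norm{S-e^{\eta X'}}_F\le c_2\eta\tau$, for any desired absolute constant $c_2>0$.

Write the polar decomposition $S=u_te^{\eta Y_t}$, so that $\eta Y_t=\frac12\log(S^\dagger S)$. On matrices with singular values in $[e^{-2},e^2]$, the map $S\mapsto\frac12\log(S^\dagger S)$ is Lipschitz with an absolute constant. For small $c_2$ we therefore have $\norm{Y_t-X'}_F\le\tau/2$. Hence $\norm{Y_t-X_t}_F\le\tau$, and the iteration is a legal instance of Step~2 of \textsc{Descend}. All iterates have polynomial bit size.

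For explicit input, $A$ is computed exactly. For black-box input we call Theorem~\ref{thm:bb} with parameter $\min\{\kappa\tau/2,\eps/T\}$, so all $T$ estimates are accurate with probability at least $1-\eps$. If some estimate has norm greater than $d+1$, the algorithm stops and reports failure. This keeps the running time polynomial on every run.

\subsubsection*{Implementation of \textsc{RoundFlag}}

The eigenvalues of $g^\dagger g$ lie between $e^{-2R(M+1)}$ and $e^{2R(M+1)}$. At a selected pair, consecutive eigenvalues differ by a factor of at least $e^{\eps R}$. So both $y$ and the projections $\pi_{S_{i,m}(g)}$ can be computed to the required accuracy in polynomial time. The nearest fraction with denominator at most $Q$ is found by continued fractions, in time polynomial in $\log Q$ and the precision.

\end{document}
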